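\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mthm}{Main Theorem}
\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\BH}{\mathbb H}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CV}{\mathcal V}
\newcommand{\CK}{\mathcal K}\newcommand{\CC}{\mathcal C}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sF}{\mathsf F}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\cd}{cd}\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Rad}{Rad}\DeclareMathOperator{\Hom}{Hom}
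\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dis}{dis}

\begin{document}

\title[Discrete subgroups of products]{Cohomological dimension of discrete
subgroups of products of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a product of simple Lie groups of higher rank, none of them in a
short list of exceptions, and let $n$ and $r$ be the dimension and the rank of
its symmetric space. We prove that an irreducible, Zariski dense, torsion-free
discrete subgroup of $G$ of cohomological dimension greater than $n-r$ is a
lattice. Without irreducibility, a finitely generated such subgroup virtually
has a lattice as a direct factor.
\end{abstract}
\maketitle

\section{Introduction}

Let $G=G_1\times\dots\times G_k$ be a product of centre-free simple Lie groups.
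Denote by $n$ the dimension of its symmetric space $X$ and by $r$ its real rank.
For $I\subset\{1,\dots,k\}$, let $G_I$ be the product of the $G_i$ with
$i\in I$, and let $n_I,r_I$ be the corresponding numbers. A subgroup
$\Gamma\subset G$ is \emph{irreducible} if it meets $G_I$ trivially for every
proper subset $I$. If $\Gamma$ is discrete and torsion-free, then it acts freely
on $X$, so its homological and cohomological dimensions satisfy
$$\hd\Gamma\le\cd\Gamma\le n.$$

By the work of Borel and Serre \cite{BS}, lattices have dimension between $n-r$
and $n$. This paper is about the converse. Some hypothesis is needed, because
the cusp groups of a lattice of $\BQ$-rank one have dimension $n-1$. The natural
one is Zariski density.

Dimension gaps were first obtained in rank one, by Kapovich \cite{Kap} and by
Connell, Farb and McReynolds \cite{CFM}. For $G$ simple, Connell, McReynolds and
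Wang conjectured that a finitely generated Zariski dense group with
$\hd\Gamma>n-r$ is a lattice \cite[Conjecture 1]{CMW}. Building on their natural
flow and on an estimate from \cite{FL}, they proved $\hd\Gamma<n-r/8$ for
non-lattices in classical simple groups of higher rank. Their proof assumes a
growth condition and a lower bound on the injectivity radius. They also raised
the problem for products \cite[\S1.1.2]{CMW}. Suppose that $G$ is isotypic with
factors of rank at least two, and that $\Gamma$ is finitely generated, Zariski
dense and projects densely to each factor. Does $\hd\Gamma\ge n-r$ force $\Gamma$
to be an irreducible lattice? We know of no earlier bound of this kind for
$k\ge2$.

We describe the groups of dimension greater than $n-r$, with no assumption on
growth or on the thin part. We have to exclude factors locally isomorphic to
\begin{equation}\label{list}
\SO(2m+1,2m+1),\ \ \SO(4m+2,\BC)\ \ (m\ge2),\qquad
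E_{6(6)},\ \ E_{6(-26)},\ \ E_6(\BC).
\end{equation}

\begin{mthm}
Suppose that every $G_i$ has real rank at least two and that none is in the list
\eqref{list}. Let $\Gamma\subset G$ be a torsion-free, Zariski dense discrete
subgroup.
\begin{enumerate}
\item If $\Gamma$ is irreducible and $\cd\Gamma>n-r$, then $\Gamma$ is a lattice.
\item If $\Gamma$ is finitely generated, then there are a partition
$\{1,\dots,k\}=I\sqcup I'$ and a subgroup $\Gamma_1\times\Gamma_2$ of finite index
in $\Gamma$ such that $\Gamma_1$ is a lattice in $G_I$, $\Gamma_2\subset G_{I'}$, and
$$\cd\Gamma_2\le n_{I'}-r_{I'}.$$
\end{enumerate}
\end{mthm}

Either of $I$ and $I'$ may be empty. The case $k=1$ is allowed, and gives the
conjecture above for these groups. Our concern is the case $k\ge2$, which has
difficulties of its own. A short element may be unipotent in one factor and
semisimple in another. A cusp group may be horospherical in some factors only.
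And $\Gamma$ may be arithmetic in some factors and transcendental in others. For
the question on products we obtain the following.

\begin{kor}\label{cor}
Let $G$ be as in the Main Theorem. Let $\Gamma$ be a finitely generated,
torsion-free, Zariski dense discrete subgroup that projects densely to every
$G_i$ and has $\hd\Gamma>n-r$. If $k=2$ or $k=3$, then $\Gamma$ is an irreducible
lattice. For any $k$, it virtually has a direct factor which is an irreducible
lattice in some $G_I$ with $|I|\ge2$.
\end{kor}

The second formulation is necessary. If $k\ge4$ and $G=G_1^k$, take the product
of irreducible cocompact lattices in $G_1^2$ and $G_1^{k-2}$. It has dense
projections and dimension $n$, so the question as posed has a negative answer.
Two points remain open here. We do not decide the borderline case
$\hd\Gamma=n-r$, and we do not treat the factors \eqref{list}. Their exclusion is
used only in section \ref{sec:generic}.

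We now outline the proof, assuming that $\Gamma$ is irreducible and not a
lattice. Section \ref{sec:prelim} collects the results we quote. In section
\ref{sec:thick} we show that cohomology in degrees above $n-r$ is detected on the
thin part of $\Gamma\bs X$. A statement of this form, with another threshold, is
the starting point of \cite{CMW}. We obtain ours by pushing skeleta to infinity
along random flats, adapting a construction of Leuzinger and Young \cite{LY}.

In section \ref{sec:thin} we replace the thin part by a poset of nilpotent
subgroups and study it by the methods of Quillen \cite{Qu}. This produces a
nilpotent subgroup whose normalizer has dimension greater than $n-r$. A
comparison of the same kind, between the dimension of a singular locus and $n-r$,
is combined with flats in \cite{ADMS} to compute the proper geometric dimension
of lattices. Section \ref{sec:large} shows that our normalizer contains a lattice
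in a unipotent group $W$, and that $W$ contains a horospherical subgroup.

We want to apply the arithmeticity theorem of Benoist and Miquel \cite{BM}, but
this horospherical subgroup need not meet $\Gamma$. Sections \ref{sec:galois} to
\ref{sec:proof} overcome this. We intersect closed orbits, as is done in
\cite{Oh98,BM}, and compare the intersections with their Galois conjugates.

\section{Preliminaries}\label{sec:prelim}

\subsection{Algebraic groups}
We view $G$ as an adjoint real algebraic group. Algebraic groups are identified
with their real points, ``connected'' means Zariski connected, and Gothic letters
denote Lie algebras. A subscript $i$ denotes projection to $G_i$ or $\g g_i$.

For an algebraic group $H$, let $d(H)$ be the dimension of its quotient by a
maximal compact subgroup. This number is additive in extensions and invariant
under isogeny, and $H$ contains a connected $\BR$-split solvable subgroup of
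dimension $d(H)$. A discrete virtually solvable subgroup of $H$ is virtually
polycyclic, and its Hirsch length $h$ is at most $d(H)$. We use Auslander's theorem
in the following form \cite[Theorem 8.24]{Rag}: \emph{a discrete Zariski dense
subgroup of a connected group $H$ has discrete image in $H/\Rad H$.}

\subsection{Parabolic subgroups}
A subgroup is \emph{horospherical} if it is the unipotent radical of a parabolic
subgroup. Fix an Iwasawa decomposition $G=KAN$. For a set $\Sigma$ of simple
restricted roots, let $\g u_\Sigma$ be the ideal of $\g n$ generated by their root
spaces, and let $\g p_\Sigma=\g l_\Sigma+\g u_\Sigma$ be its normalizer. We need
three standard facts.

\begin{itemize}
\item[(P1)] Let $\g p=\g l+\g v$ be a proper parabolic subalgebra of a simple Lie
algebra. The centralizer of $\g v$ is the centre of $\g v$. It is the last
non-zero term of the lower central series of $\g v$, and an irreducible
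$\g l$-module.
\item[(P2)] The Lie algebra of a unipotent subgroup contains only finitely many
horospherical subalgebras of $\g g_\BC$, and their sum is horospherical. Indeed,
if $\g b$ is a Borel subalgebra and $\g v\subset[\g b,\g b]$, then the parabolic
subalgebra $\g v^\perp$ contains $\g b$. Here $\perp$ refers to the Killing form.
\item[(P3)] Every connected unipotent subgroup $U$ of a reductive group lies in
the unipotent radical of a parabolic subgroup containing the normalizer of $U$
\cite{BT}.
\end{itemize}

\subsection{Discrete subgroups}
A discrete Zariski dense subgroup of a unipotent group $W$ is a cocompact lattice.
It defines a $\BQ$-structure on $\g w$, and a subalgebra is rational exactly when
the corresponding subgroup meets the lattice in a lattice \cite[Chapter 2]{Rag}.

\begin{sat}[Benoist--Miquel \cite{BM}]\label{BM}
Let $G$ be semisimple of real rank at least two. A Zariski dense discrete subgroup
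that contains an irreducible lattice of a non-trivial horospherical subgroup is an
irreducible arithmetic lattice.
\end{sat}

\emph{From here to the end of subsection \ref{sub:irr}, $G$ is as in the Main
Theorem, and $\Gamma$ is a torsion-free, irreducible, Zariski dense discrete
subgroup which is not a lattice.} Passing to a subgroup of finite index, we assume
that $\Gamma$ lies in the identity component $G^\circ$ for the Lie topology.
Irreducibility says that all components of a non-trivial element of $\Gamma$ are
non-trivial.

\begin{lem}\label{decay}
Let $\pi$ be the representation of $G^\circ$ on $L^2(\Gamma\bs G^\circ)$. There are
$c,\kappa>0$ such that
$|\langle\pi(a)u,v\rangle|\le ce^{-\kappa\|\log a\|}\|u\|\|v\|$ for all $a\in A$ and
all $K$-invariant $u,v$.
\end{lem}

\begin{proof}
For a simple group of rank at least two, this estimate holds in every unitary
representation without invariant vectors \cite{Cow,Oh02}. Applying it to the factor
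in which $a$ is largest, we need only show that no $G_i^\circ$ fixes a non-zero
vector. Such a vector is invariant under the closure $B$ of $\Gamma G_i^\circ$.
Being square integrable, it forces $\Gamma$ to be a lattice in $B$. By Zariski
density $B^\circ=G_I^\circ$ for some $I\ni i$, so $\Gamma\cap G_I$ is a lattice in
$G_I$. This contradicts our assumptions.
\end{proof}

\section{The thick part}\label{sec:thick}

Put $\CM=\Gamma\bs X$ and $\dis(x)=\min_{\gamma\ne1}\operatorname{dist}(x,\gamma x)$.
Let $\varepsilon<1$ be a Margulis constant for $X$, and let
$T=\{x\in X:\dis(x)<\varepsilon\}$. The goal of this section is the following.

\begin{prop}\label{thick}
For every $\Gamma$-module $\CL$ and every $j>n-r$, the restriction map
$H^j(\Gamma;\CL)\to H^j(\Gamma\bs T;\CL)$ is injective.
\end{prop}

For $x\in X$, let $\nu_x$ be the probability measure on the set of chambers at
infinity that is invariant under the stabilizer of $x$. Let $C(x,\xi)$ be the closed
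Weyl cone from $x$ to the chamber $\xi$. If $\operatorname{dist}(x,x')\le1$, then
$\nu_x\le c_0\nu_{x'}$ for a constant $c_0$, and corresponding points of $C(x,\xi)$
and $C(x',\xi)$ are at distance at most $1$. Let $B_\rho\subset\CM$ be the ball of
radius $\rho$ about a base point, with $B_\rho=\emptyset$ for $\rho<0$.

\begin{lem}\label{good}
Given $\beta>0$, there is a function $\rho$ on the closed set
$\{\dis\ge\varepsilon/4\}\subset\CM$, tending to infinity at infinity, with the
following property. Call $\xi$ \emph{good for $x$} if $C(x,\xi)$ maps properly to
$\CM$ and its image misses $B_{\rho(x)}$. Then the good chambers have
$\nu_x$-measure at least $1-\beta$.
\end{lem}

\begin{proof}
The points of a Weyl cone are indexed by $a\in A^+$. Let $p_\rho(x,a)$ be the
$\nu_x$-probability that the point of index $a$ projects into $B_\rho$. Then
$p_\rho(x,a)\le c_0\,p_{\rho+1}(x',a)$ for $x'$ in the ball $D$ of radius
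$\varepsilon/10$ about $x$, and $D$ embeds in $\CM$. Averaging over $D$ and using
Lemma \ref{decay}, we get
$$p_\rho(x,a)\le c_1\langle\pi(a)1_{B_{\rho+1}},1_D\rangle
\le c_\rho e^{-\kappa\|\log a\|}.$$
Now sum over a $1$-net in $A^+$, with $\rho+1$ in place of $\rho$. The probability
that some point of $C(x,\xi)$ at distance at least $t$ from $x$ projects into
$B_\rho$ is at most $c'_\rho e^{-\kappa t/2}$, uniformly in $x$. So almost every cone
maps properly. Also, for fixed $\rho$, the probability of meeting $B_\rho$ at all
tends to $0$ as $x$ leaves compact sets. It suffices to let $\rho(x)$ grow slowly
enough.
\end{proof}

Triangulate $\CM$ by simplices of diameter less than $\varepsilon/4$, and let $Y$ be
the union of the closed simplices not contained in $\Gamma\bs T$. Then
$\dis\ge\varepsilon/2$ on $Y$. Choose a maximal $\varepsilon/100$-separated subset of
$Y$ and lift it to $X$. Let $\CK$ be the nerve of the balls of radius
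$\varepsilon/50$ about the lifted points.

The complex $\CK$ has bounded valence, $\Gamma$ acts freely on it, and the vertices
of a simplex lie in distinct orbits. Centres of mass define an equivariant map
$f:\CK\to X$, which is proper modulo $\Gamma$. A partition of unity shows that
$Y\to\CM$ factors through $\Gamma\bs\CK$ up to proper homotopy.

\begin{lem}\label{push}
The map $\Gamma\bs\CK^{(r-1)}\to\CM$ extends to a proper map
$$\big(\Gamma\bs\CK^{(r-1)}\big)\times[0,\infty)\to\CM.$$
\end{lem}

\begin{proof}
For a simplex $\sigma$ of dimension at most $r-1$, let $x_\sigma$ be the image of its
barycentre. Choose chambers $\xi_\sigma$ with law $\nu_{x_\sigma}$, equivariantly, and
independently for distinct orbits. Define finite sets of chambers $\CC(\sigma)$ by
induction. For a vertex, $\CC(\sigma)=\{\xi_\sigma\}$. In general $\xi_\sigma$ is
almost surely opposite to every chamber of $\CC(\tau)$, for all proper faces $\tau$.
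We let $\CC(\sigma)$ consist of the chambers of the apartments spanned by these
opposite pairs. Its size is at most a constant $m_0$.

Each member of $\CC(\sigma)$ is a $G$-equivariant function of the $\xi_\tau$ with
$\tau\subset\sigma$. If all these had law $\nu_{x_\sigma}$, that member would also have
law $\nu_{x_\sigma}$, by invariance. Let $\mathcal E_\sigma$ be the event that
$\CC(\sigma)$ is defined and consists of chambers good for $x_\sigma$. It follows that
$\mathcal E_\sigma$ has probability at least $1-c_0^{2^r}m_0\beta$.

Each event involves boundedly many variables, and each variable occurs in boundedly
many events. By inner regularity, shrink each event to a compact set, losing
probability at most $\beta$. For small $\beta$, the Lov\'asz local lemma \cite{AS}
shows that any finitely many of these compact events occur together. By compactness
they all occur together. Fix such an outcome.

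A finite union of apartments with a common chamber is $(r-2)$-connected. Indeed,
its $(r-2)$-skeleton contains no antipode of an interior point of that chamber, and
so contracts to this point along Tits geodesics. Hence we can build, skeleton by
skeleton, an equivariant map $\Omega$ from $\CK^{(r-1)}$ to the Tits building that
sends $\sigma$ into the union of the chambers in $\CC(\sigma)$.

Send $(y,t)$ to the point at distance $t$ on the ray from $f(y)$ to $\Omega(y)$. The
image of $\sigma\times[0,\infty)$ stays within distance $1$ of finitely many cones that
are good for $x_\sigma$. So it maps properly to $\CM$ and misses
$B_{\rho(x_\sigma)-1}$. Since $\rho(x_\sigma)\to\infty$, the whole map is proper.
\end{proof}

\begin{proof}[Proof of Proposition \ref{thick}]
The product of a locally finite complex with $[0,\infty)$ has trivial locally finite
homology. So Lemma \ref{push} shows that $H_q^{lf}(Y;\CL)\to H_q^{lf}(\CM;\CL)$ is zero
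for $q\le r-1$. By Poincar\'e duality, $H^j(\CM,\CM\setminus Y;\CL)\to H^j(\CM;\CL)$ is
zero for $j>n-r$. Thus restriction to $\CM\setminus Y$ is injective, and
$\CM\setminus Y\subset\Gamma\bs T$.
\end{proof}

\section{The thin part}\label{sec:thin}

\subsection{An upper bound for the dimension}
Let $\Lambda$ be a subgroup of $\Gamma$, and let $H$ be the identity component of its
Zariski closure. A dominant homomorphism of algebraic groups $\varphi:H\to H_1$ is
\emph{admissible} if $\varphi(\Lambda\cap H)$ is discrete and $\Lambda\cap\ker\varphi$ is
virtually solvable. Put
$$\delta(\Lambda)=\min_\varphi\big(h(\Lambda\cap\ker\varphi)+d(H_1)\big).$$
This number does not increase on passing to subgroups, and it is constant on
commensurability classes. The group $\Lambda\cap H$ acts on a contractible manifold of
dimension $d(H_1)$ with stabilizers of cohomological dimension
$h(\Lambda\cap\ker\varphi)$. Therefore
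$$\cd\Lambda\le\delta(\Lambda).$$
By Auslander's theorem we may divide $H_1$ by its radical, and then by its compact
factors. So the minimum is attained with $H_1$ semisimple without compact factors.

Let $\CN(\Lambda)$ be the poset of non-trivial connected nilpotent algebraic subgroups
$U$ in which $\Lambda\cap U$ is Zariski dense. Let $F(\Lambda)$ be the largest member of
$\CN(\Lambda)\cup\{1\}$ normalized by $H$. It exists because a product of normal
nilpotent subgroups is nilpotent, and it is normalized by $\Lambda$.

\begin{lem}\label{drop}
If $U\in\CN(\Lambda)$ is not contained in $F(\Lambda)$, then
$\delta(N_\Lambda(U))<\delta(\Lambda)$.
\end{lem}

\begin{proof}
We may assume $\Lambda\subset H$. Take a minimizing $\varphi$ with $H_1$ semisimple
without compact factors, and put $\Lambda'=N_\Lambda(U)$ and
$\Lambda_1=\Lambda\cap\ker\varphi$. Suppose that $\delta(\Lambda')=\delta(\Lambda)$. Then
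$\Lambda'\cap\Lambda_1$ has finite index in $\Lambda_1$. Moreover the identity component
$H_1'$ of the Zariski closure of $\varphi(\Lambda')$ has $d(H_1')=d(H_1)$. So $H_1'$
contains an Iwasawa subgroup $A'N'$ of $H_1$.

The nilpotent group $\varphi(U)$ is normal in $H_1'$. Its maximal torus is then central
in $H_1'$, so it centralizes $A'N'$ and is trivial. Thus $\varphi(U)$ is unipotent, with
lattice $\varphi(\Lambda\cap U)$. As $\Lambda'$ preserves this lattice, $H_1'$ fixes the
vector in $\bigwedge\g h_1$ given by a basis of the Lie algebra of $\varphi(U)$. The
$H_1$-orbit of this vector is bounded, so $H_1$ fixes it. Hence $\varphi(U)$ is normal
in $H_1$, and therefore trivial.

So $U\in\CN(\Lambda_1)$, and $U$ is normalized by a subgroup of finite index in
$\Lambda_1$. This gives $U\subset F(\Lambda_1)\subset F(\Lambda)$.
\end{proof}

\subsection{The poset of nilpotent subgroups}
Let $\Lambda$ act on a poset $\CV$. We write $H^*_\Lambda(\CV)$ for the cohomology of the
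Borel construction, with coefficients in an arbitrary module, and we put
$$\widehat H^j(\Lambda,\CV)=H^j_\Lambda(\operatorname{Cone}\CV,\CV).$$
This vanishes if $\CV$ is contractible, and it equals $H^j(\Lambda)$ if $\CV$ is empty.

Let $U\in\CN(\Lambda)$ and $\Lambda'=N_\Lambda(U)$. Send $U'>U$ to the identity component of
the Zariski closure of $\Lambda'\cap U'$. This group is larger than $U$, because a subgroup
of infinite index in a finitely generated nilpotent group has infinite index in its
normalizer. We obtain a $\Lambda'$-equivariant deformation retraction of
$\CN(\Lambda)_{>U}$ onto $\CN(\Lambda')_{>U}$.

Now let $\CV'\subset\CV$ be invariant, upward closed subposets of $\CN(\Lambda)$. Add the
elements of $\CV\setminus\CV'$ to $\CV'$ in order of decreasing dimension. At each stage
one cones off the posets $\CN(\Lambda)_{>U}$. Shapiro's lemma gives:
\begin{equation}\label{filter}
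\begin{gathered}
\text{if } H^j_\Lambda(\CV,\CV')\ne0,\text{ then }
\widehat H^j\big(N_\Lambda(U),\CN(N_\Lambda(U))_{>U}\big)\ne0\\
\text{for some } U\in\CV\setminus\CV'.
\end{gathered}
\end{equation}

\begin{lem}\label{links}
If $\Lambda$ normalizes $U_0\in\CN(\Lambda)$, then
$\widehat H^j(\Lambda,\CN(\Lambda)_{>U_0})=0$ for $j>\delta(\Lambda)$.
\end{lem}

\begin{proof}
We argue by induction on $\delta(\Lambda)$. Put $\CV=\CN(\Lambda)_{>U_0}$ and $F=F(\Lambda)$.
For $U\in\CV$, let $U_F\supset U_0$ be the identity component of the Zariski closure of
$\Lambda\cap U\cap F$. The subposet $\CV'=\{U:U_F\ne U_0\}$ is upward closed. It is empty
if $F=U_0$. Otherwise the relations $U\ge U_F\le F$ contract it. In both cases
$\widehat H^j(\Lambda,\CV')=0$ for $j>\delta(\Lambda)\ge\cd\Lambda$.

No $U\in\CV\setminus\CV'$ lies in $F$. So Lemma \ref{drop}, the induction hypothesis and
\eqref{filter} give $H_\Lambda^{j-1}(\CV,\CV')=0$. The claim follows from the exact sequence
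$$H_\Lambda^{j-1}(\CV,\CV')\to\widehat H^j(\Lambda,\CV)\to\widehat H^j(\Lambda,\CV').\qedhere$$
\end{proof}

\begin{prop}\label{thin}
If $\cd\Gamma>n-r$, then $\delta(N_\Gamma(U))>n-r$ for some $U\in\CN(\Gamma)$.
\end{prop}

\begin{proof}
The set $T$ is covered by the sets $\{x:\operatorname{dist}(x,\gamma x)<\varepsilon\}$ with
$\gamma\ne1$, so it maps equivariantly to the nerve of this cover. By the Margulis lemma,
the vertices of a simplex of the nerve generate an infinite virtually nilpotent group.
Taking the identity component of its Zariski closure maps the poset of simplices to
$\CN(\Gamma)$. So the restriction in Proposition \ref{thick} factors through
$H^j_\Gamma(\CN(\Gamma))$, and this group is non-zero for $j=\cd\Gamma$ and suitable
coefficients. Apply \eqref{filter} with $\CV'=\emptyset$, and then Lemma \ref{links}.
\end{proof}

\section{Subgroups of large dimension}\label{sec:large}

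\subsection{Algebraic subgroups}
We first show that an algebraic subgroup with an orbit of codimension less than $r$ in $X$
contains a large normal subgroup of a parabolic.

\begin{lem}\label{torus}
Let $H'\subset G$ be a connected algebraic subgroup that contains no $G_i$ and has
$d(H')>n-r$. There are a proper parabolic subgroup $P=L\ltimes V$ containing $H'$ and a
connected normal subgroup $E$ of $L$, generated by split tori, such that:
\begin{enumerate}
\item $EV\subset H'$ and $\g v=[\g e+\g v,\g v]$;
\item $\g e_i\ne0$ if and only if $\g v_i\ne0$;
\item $d(H')-d(E)\le n-r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q$ be minimal among the parabolic subgroups containing $H'$; we allow $Q=G$. Choose a
connected split solvable $S_0\subset H'$ of dimension $d(H')$. After conjugating,
$S_0\subset AN\subset Q$ and $\g q=\g p_{\Sigma_Q}$ is standard.

The torus $A$ acts on the irreducible variety $AN/S_0$, which has dimension $n-d(H')$. For
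a torus, the generic stabilizer is the kernel of the action. So the identity component $A_1$
of the kernel satisfies
$$\dim A_1\ge r-n+d(H')>0.$$
Let $\Theta$ be the set of simple roots that are non-zero on $\g a_1$. The kernel of the
action of $AN$ is normal in $AN$, lies in $S_0$, and contains $A_1$. Therefore
$\g a_1+\g u_\Theta\subset\g h'$. Note that $\g a_1+\g u_\Theta$ is an ideal of $\g p_\Theta$.

By (P3) and the minimality of $Q$, the image $\g h''$ of $\g h'$ in the Levi quotient
$\g l_Q$ is reductive. So it is stable under a Cartan involution of $\g l_Q$ \cite{Mos}.
Consider a simple factor of $\g l_Q$ with a simple root in $\Theta$. Then $\g h''$ contains a
non-zero horospherical subalgebra of this factor, hence also an opposite one, hence the whole
factor. It follows that $Q=H'\,(Q\cap P_\Theta)$ over $\BC$. So all $Q$-conjugates of $\g a_1$
lie in $\g h'$, and $\g h'$ contains the ideal of $\g q$ generated by $\g a_1$.

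Let $\g e$ be the ideal of $\g l_Q$ generated by $\g a_1$. Let $\Sigma$ be the set of
$\beta\in\Sigma_Q$ that are non-zero on $\g e\cap\g a$, and put $P=P_\Sigma\supset Q$. The root
spaces of the $\beta\in\Sigma$ lie in $[\g e,\g v]$ and generate $\g v$ as an ideal. A root in
$\Sigma_Q\setminus\Sigma$ vanishes on $\g e\cap\g a$, so its root space and the opposite one
commute with $\g e$. Thus $\g e$ is an ideal of $\g l=\g l_\Sigma$, and (1) follows.

If $\g e_i\ne0$ and $\g v_i=0$, then $\g e$ contains $\g g_i$, which is excluded. The converse
implication in (2) is clear. Finally, $d(E)\ge\dim A_1$ gives (3).
\end{proof}

\subsection{Discrete subgroups}
We combine Lemma \ref{torus} with Proposition \ref{thin}. A homomorphism from a discrete group
is \emph{proper} if it has finite kernel and discrete image.

\begin{prop}\label{cusp}
Suppose that $\cd\Gamma>n-r$. There are a connected algebraic group $H$ in which
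$\Lambda=\Gamma\cap H$ is Zariski dense, a normal unipotent subgroup $W$ of $H$ in which
$\Delta=\Gamma\cap W$ is a lattice, and groups $P=L\ltimes V$ and $E$ satisfying part
\textup{(2)} of Lemma \ref{torus}, such that:
\begin{enumerate}
\item $1\ne V\subset W$ and $E\subset H\subset P$;
\item $E$ is a connected normal subgroup of $L$ generated by split tori, and $EW$ is normal in $H$;
\item the homomorphism $\Lambda/\Delta\to H/EW$ is not proper.
\end{enumerate}
\end{prop}

\begin{proof}
Take $U$ from Proposition \ref{thin}, and let $H$ be the identity component of the Zariski closure
of $N_\Gamma(U)$. Then $\delta(\Lambda)>n-r$. By irreducibility $U$ projects non-trivially to every
factor, so $H$ contains no $G_i$.

Let $W$ be the largest normal unipotent subgroup of $H$ in which $\Gamma$ is Zariski dense. Let $R$
be the identity component of the Zariski closure of $\Lambda\cap\Rad H$. It is normal in $H$. The
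group $[H,R]$ is unipotent and is the Zariski closure of $[\Lambda,\Lambda\cap R]$. Hence
$[H,R]\subset W\subset R$. Put $H'=RS$, where $S$ is a semisimple Levi subgroup of $H$.

We claim the following. Let $W\subset H_0\subset H'$ with $H_0$ connected and normal in $H$. If
$\Lambda/\Delta\to H/H_0$ is proper, then
\begin{equation}\label{bound}
\delta(\Lambda)\le d(H')-d(H_0/W).
\end{equation}
Indeed, by Auslander's theorem, the quotient map $\varphi$ to $H/H_0\Rad H$ is admissible. The group
$\Lambda\cap\ker\varphi$ is virtually solvable and normal in $\Lambda$, so it lies virtually in $R$.
Its Hirsch length is therefore at most $\dim W+d(RH_0/H_0)$. Since $H'/RH_0$ is isogenous to the
image of $\varphi$, we get \eqref{bound}.

Taking $H_0=W$ in \eqref{bound} shows that $d(H')>n-r$. So Lemma \ref{torus} applies to $H'$. The
group $V$ is unipotent and normal in $H'$, so it lies in $R$. Hence
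$\g v=[\g e+\g v,\g v]\subset[\g h,\g r]\subset\g w$. By (P2), the connected group $H$ normalizes $V$,
so $H\subset P$. Since $EV$ is normal in $P$, the group $EW$ is normal in $H$.

If (3) failed, then \eqref{bound} with $H_0=EW$ would give
$\delta(\Lambda)\le d(H')-d(E)\le n-r$, a contradiction.
\end{proof}

\emph{Until the end of subsection \ref{sub:irr} we assume that $\cd\Gamma>n-r$, and we keep the
notation of Proposition \ref{cusp}.} Let $I_0=\{i:\g v_i\ne0\}$, and let $\g z$ be the centre of
$\g w$. For $i\in I_0$, fact (P1) shows that $\g z_i$ lies in the centre of $\g v_i$. In particular
$\g z_i\subset\g z$. The algebra $\g e$ is the sum of a split central subalgebra of $\g l$ and some
non-compact simple factors of $\g l$.

\section{Closed orbits and Galois conjugation}\label{sec:galois}

\subsection{Closed orbits}
For a non-zero rational subspace $\g y\subset\g z$, let $\omega_{\g y}\in\bigwedge\g g$ be the wedge
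of a basis of the lattice $\g y\cap\log\Delta$.

\begin{lem}\label{closed}
The orbit $\Gamma\omega_{\g y}$ is closed and discrete. The stabilizer in $W$ of any of its points has
rational Lie algebra.
\end{lem}

\begin{proof}
The logarithms of the unipotent elements of $\Gamma$ form a closed discrete subset of $\g g$. Suppose
that $\gamma\omega_{\g y}$ is bounded. Then the lattice $\Ad(\gamma)(\g y\cap\log\Delta)$ has bounded
covolume and no short vectors. By Minkowski's theorem it has a bounded basis, which leaves finitely
many possibilities.

For $y\in\Gamma\omega_{\g y}$, the orbit $\Delta y$ is closed. So the stabilizer $W_y$ has a closed
orbit in the compact space $\Delta\bs W$, and $\Delta\cap W_y$ is a lattice in $W_y$.
\end{proof}

\subsection{Galois conjugation}
Write $G_\BC$ as a product of simple complex groups $\mathbf G_a$, and let $\rho_a:\Gamma\to\mathbf G_a$
be the projections. Fix Chevalley bases, so that $\Aut(\BC)$ acts on each $\mathbf G_a$ and on its Lie
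algebra. Call $a$ \emph{algebraic} if, for every $\tau\in\Aut(\BC)$, the homomorphism $\tau\circ\rho_a$ is
the composition of some $\rho_b$ with an isomorphism $\mathbf G_b\to\mathbf G_a$.

\begin{lem}\label{transc}
If $i\in I_0$, then no simple factor of $(G_i)_\BC$ is algebraic.
\end{lem}

\begin{proof}
Suppose that such a factor $a$ is algebraic. The function $\tr\Ad\rho_a$ has finitely many conjugates, so
its values generate a number field. By Vinberg's theorem \cite{Vin}, $\rho_a(\Gamma)$ lies in the rational
points of a form of $\mathbf G_a$ over this field. Restriction of scalars gives a set $I\ni i$ and a
$\BQ$-form of $G_I$ whose rational points contain the projection of $\Gamma$.

The projection of $W$ to $G_I$ is then a $\BQ$-subgroup, and its integer points are commensurable with the
projection of $\Delta$. It contains $V_i$. By (P2), the largest horospherical subgroup that it contains is
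non-trivial and defined over $\BQ$.

Let $\Gamma_0\subset\Gamma$ be the preimage of $G_I(\BZ)$. It is infinite and commensurated by $\Gamma$, so
the identity component of its Zariski closure is normal in $G$. By irreducibility, $\Gamma_0$ is Zariski
dense in $G$. Its projection to $G_I$ is injective and discrete, and it contains an irreducible
horospherical lattice. By Theorem \ref{BM}, this projection is an irreducible lattice in $G_I$.

Suppose that $j\notin I$. By Margulis superrigidity \cite{Mar}, the Zariski dense homomorphism
$\Gamma_0\to G_j$ extends to an algebraic homomorphism $G_I\to G_j$. This contradicts the density of
$\Gamma_0$ in $G_I\times G_j$. So $G_I=G$ and $\Gamma$ is a lattice, contrary to our assumption.
\end{proof}

We say that a property holds for \emph{generic} $g$ if it holds on a non-empty Zariski open subset of $G$.
The space $\End(\g w)$ inherits a $\BQ$-structure from $\g w$.

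\begin{lem}\label{invariant}
Let $\Phi$ be a rational map, defined over $\BR$, from $G$ to a Grassmannian of $\g w$ or of $\End(\g w)$.
Suppose that $\Phi(\gamma)$ is a rational subspace for generic $\gamma\in\Gamma$. Then $\Phi$ is invariant
under translation by $G_i$ for every $i\in I_0$.
\end{lem}

\begin{proof}
Let $\mathbf G_a$ be a factor of $(G_i)_\BC$, and let $\tau$ witness that $a$ is not algebraic. Let
$\mathcal G\subset G_\BC\times G_\BC$ be the Zariski closure of $\{(\gamma,\tau\gamma):\gamma\in\Gamma\}$.
By Goursat's lemma, $\mathcal G$ contains $1\times\mathbf G_a$.

Let $\psi:\g w_\BC\to\tau(\g w_\BC)$ be the $\BC$-linear map that agrees with $\tau$ on the rational points of
$\g w$. Both $\psi$ and $\tau$ also act on endomorphisms, by conjugation. The map
$\Phi^\tau(g)=\tau\Phi(\tau^{-1}g)$ is again a rational map. When $\Phi(\gamma)$ is a rational subspace we have
$\psi\Phi(\gamma)=\Phi^\tau(\tau\gamma)$. Hence
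$$\psi\Phi(g)=\Phi^\tau(g')\qquad\text{for generic }(g,g')\in\mathcal G.$$
For $u\in\mathbf G_a$ we may take $(g,g')=(\gamma,\tau(u\gamma))$. This gives $\Phi(u\gamma)=\Phi(\gamma)$ for
generic $\gamma$ and $u$, and the lemma follows by density.
\end{proof}

\begin{kor}\label{free}
Let $\g y\subset\g z$ be a non-zero rational subspace. For generic $g$, no non-zero element of $\g w$
annihilates $g\omega_{\g y}$.
\end{kor}

\begin{proof}
Let $\g c$ be the annihilator of $\omega_{\g y}$ in $\g g$, and fix $i\in I_0$. By Lemma \ref{closed}, Lemma
\ref{invariant} applies to $\Phi(g)=\g w\cap\Ad(g)\g c$. Let $\gamma$ be generic and $x\in\Phi(\gamma)$. Then
$\Ad(u)x\in\Ad(\gamma)\g c$ for all $u\in G_i$. If $x_i\ne0$, the differences $\Ad(u)x-x$ span $\g g_i$, so
$\g g_i\subset\g c$. This is impossible, because $\g y_i$ is non-zero by irreducibility and is abelian.

So the rational subalgebra $\Phi(\gamma)$ projects trivially to $\g g_i$. By irreducibility it is zero.
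\end{proof}

\section{Generic stabilizers}\label{sec:generic}

From now on $\omega=\omega_{\g z}$, and $\g c$ is its annihilator in $\g g$. The group $\Lambda$ preserves a
lattice in $\g z$, so $H$ fixes $\omega$. We show that generic translates of $\omega$ are also fixed by a copy
of $E$.

\begin{prop}\label{generic}
For generic $g\in G$ there is $p\in P$ with $\Ad(p)\g e\subset\Ad(g)\g c$.
\end{prop}

The space $\g z$ is the direct sum of the $\g z_i$ for $i\in I_0$ and a subspace of the remaining factors, on
which $\g e$ acts trivially. Also $\g e$ has trace zero on $\g z$. So it suffices to prove the following for
each $i\in I_0$.
\begin{itemize}
\item[$(*)$] For generic $g\in G_i$ there is $p\in P_i$ such that, for all $x\in\g e_i$, the element $\Ad(p)x$
normalizes $\Ad(g)\g z_i$ and acts on it with trace $-\tr(\ad x|\g z_i)$.
\end{itemize}
The split centre of $\g l_i$ acts on the centre of $\g v_i$ by scalars, and simple factors act with trace zero.
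Let $w_0$ be the longest element of the restricted Weyl group of $G_i$. Since $G_i$ is not in the list
\eqref{list}, either $w_0=-1$, or $G_i$ is locally isomorphic to $\SL(m,D)$ with $D=\BR$, $\BC$ or $\BH$.

\subsection{Groups with $w_0=-1$}\label{sub:easy}
Here $w_0$ normalizes $\g l_i$ and each of its non-compact simple factors. A generic $g$ has the form $vw_0q$
with $v\in V_i$ and $q\in P_i$. Since $\g e_i+\g v_i$ is an ideal of $\g p_i$, the space $\Ad(q)\g z_i$ is an
$\g e_i$-submodule of the centre of $\g v_i$. So $\Ad(w_0q)\g z_i$ is an $\g e_i$-submodule of the centre of the
opposite nilradical, where the split centre acts by the opposite scalars. Thus $(*)$ holds with $p=v$.

\subsection{Special linear groups}
The group $P_i$ stabilizes a flag in $D^m$. We call the dimensions of its proper non-zero members the
\emph{cuts}. Let $\sA$ be the smallest member and $\sB$ the quotient of $D^m$ by the largest, of dimensions $a$ and
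$b$. The centre of $\g v_i$ is $\Hom(\sB,\sA)$. Passing to the dual if necessary, we assume $a\le b$.

We use bases $e_1,\dots,e_m$ adapted to the flag. A generic $g$ has the form $uw_0q$ with $u$ and $q$ upper
triangular. The elementary matrix $E_{s,s+1}$ lies in $\g v_i$ whenever $s$ is a cut.

\begin{lem}\label{rank}
If $z\in\g z$ is rational and non-zero, then $z_i$ has rank $a$. Moreover, every cut equals $a$ or $m-a$.
\end{lem}

\begin{proof}
Let $t\ge1$ be the rank of $z_i$. Choose the basis so that its image and kernel are spanned by the first $t$ and
the first $m-t$ vectors. For $g=uw_0q$, the image and kernel of $\Ad(u^{-1}g)z_i$ are spanned by the last $t$ and
the last $m-t$ vectors. This matrix commutes with $E_{s,s+1}$ if $t<s<m-t$. By Corollary \ref{free}, no such $s$ is
a cut. But all cuts satisfy $t\le a\le s\le m-b\le m-t$, so they lie in $\{t,m-t\}$. As $t\le a\le b$, this
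forces $t=a$.
\end{proof}

Suppose first that $a=b$. Then $w_0$ normalizes $\g l_i$. It interchanges $\g{sl}(\sA)$ and $\g{sl}(\sB)$, and the
middle block, if there is one, acts trivially on $\Hom(\sB,\sA)$ and $\Hom(\sA,\sB)$. If $\g e_i$ contains neither
$\g{sl}(\sA)$ nor $\g{sl}(\sB)$, the argument of subsection \ref{sub:easy} applies. Otherwise $\g z_i$ is a module
for one of them, and it contains an isomorphism by Lemma \ref{rank}. So $\g z_i=\Hom(\sB,\sA)$, and $(*)$ again holds
with $p=v$.

Now suppose that $a<b$. Then $a$ is the only cut, $\g v_i=\Hom(\sB,\sA)$, and $\g w_i=\g w'\oplus\g v_i$ with
$\g w'=\g w_i\cap\g l_i$.

\begin{lem}
The algebra $\g w'$ acts trivially on $\sA$.
\end{lem}

\begin{proof}
For a unipotent $\g w'$-module $Y$, let $\ell(Y)$ be the largest $c$ with $(\g w')^cY\ne0$. This is the largest
degree of a matrix coefficient of $Y$, for the filtration of the polynomial functions on $\exp\g w'$ dual to the
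powers of the augmentation ideal. The associated graded ring is a polynomial ring, so $\ell$ is additive on tensor
products. After complexifying if $D\ne\BR$, we get $\ell(\g v_i)=\ell(\sA)+\ell(\sB)$.

Let $\g y$ be the last non-zero term of the lower central series of $\g w$. It is rational and central, so
$0\ne\g y_i\subset\g v_i$. It follows that $\g y_i=(\g w')^c\g v_i$ with $c=\ell(\g v_i)$. If $\g w'\sA\ne0$, then
$$c>\ell(\sB)=\ell\big(\Hom(\sB,\sA/\g w'\sA)\big).$$
So $\g y_i\subset\Hom(\sB,\g w'\sA)$, contradicting Lemma \ref{rank}.
\end{proof}

Consequently $\g z_i=\Hom(D^m/\sF,\sA)$, where $\sF=\sA+\g w'D^m$. Let $f=\dim\sF$, and choose the basis adapted to
$\sA\subset\sF$. Then $u^{-1}g\sA$ and $u^{-1}g\sF$ are spanned by the last $a$ and the last $f$ vectors. The nilpotent
matrix $E_{a,a+1}$ preserves both spaces unless $m-a=a$ or $m-f=a$. By Corollary \ref{free}, we must have $m-f=a$.

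In particular $\sF\ne\sA$. Since $H$ preserves $\sF$, the algebra $\g e_i$ does not contain $\g{sl}(\sB)$. So, after
conjugating in $P_i$, it lies in the sum of $\g{sl}(\sA)$ and the split centre of the block diagonal Levi subalgebra.
On the other hand,
$$\Ad(u^{-1}g)\g z_i=\Hom\big(\langle e_1,\dots,e_a\rangle,\langle e_{m-a+1},\dots,e_m\rangle\big).$$
This space is normalized by $\g{sl}(\sA)$, and the split centre acts on it by the scalars opposite to those on
$\g z_i$. This proves $(*)$, and with it Proposition \ref{generic}.

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Irreducible groups}\label{sub:irr}
We derive a contradiction from the standing assumptions, in three steps.

\begin{lem}\label{step1}
There is a connected normal subgroup $M$ of $H$ containing $W$, with $\dim(M\cap EW)>\dim W$, such that the
following holds for generic $\gamma\in\Gamma$. The algebra $\g j_\gamma=\g m\cap\Ad(\gamma)\g c$ is a complement of
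$\g w$ in $\g m$, and $\Gamma$ is Zariski dense in the corresponding connected group.
\end{lem}

\begin{proof}
For a neighbourhood $O$ of the identity in $H$, let $\Lambda_O$ be the group generated by $\Lambda\cap OEW$. For all
small $O$ its Zariski closure is one and the same group $M^+$. So $M^+$ is normalized by $\Lambda$, and hence by $H$.
Let $M\supset W$ be its identity component.

Suppose that $M\cap EW$ had dimension $\dim W$. Then $M^+/W\to H/EW$ would have finite kernel, and so would be a proper
map. As $\Lambda/\Delta$ is discrete in $H/W$, this would contradict Proposition \ref{cusp}(3).

Let $\gamma$ be generic and $y=\gamma\omega$. By Proposition \ref{generic} we have $EW=WE'$, where $E'=pEp^{-1}$ fixes
$y$. Write $W=\Delta B$ with $B$ compact. If $\lambda\in\Lambda\cap OEW$, then
$$\lambda y\in OWy=WOy=\Delta BOy.$$
Since $\Gamma\omega$ is closed and discrete, $\Gamma\omega\cap BOy\subset By$ for small $O$. So $\lambda y\in Wy$.

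Thus $\Lambda_O$ acts on $\Gamma\omega\cap Wy$, which is a finite union of $\Delta$-orbits. It follows that the product of
$\Delta$ with the stabilizer of $y$ in $\Lambda_O$ has finite index in $\Lambda_O$. So the Lie algebra of the Zariski
closure of this stabilizer maps onto $\g m/\g w$. It lies in $\g j_\gamma$, and $\g j_\gamma\cap\g w=0$ by Corollary
\ref{free}. Hence it equals $\g j_\gamma$.
\end{proof}

Put $\g j_g=\g m\cap\Ad(g)\g c$. This is a complement of $\g w$ in $\g m$ for all generic $g$. Fix a generic
$\gamma\in\Gamma$, take $p$ as in Proposition \ref{generic}, and let
$$\g i=\g m\cap\Ad(p)\g e=\g j_\gamma\cap(\g e+\g w).$$
This is a non-zero ideal of $\g j_\gamma$ and of the Levi subalgebra $\Ad(p)\g l$. It is the sum of a split central part
and some non-compact simple factors.

\begin{lem}\label{step2}
The group $W$ is abelian.
\end{lem}

\begin{proof}
Choose $i\in I_0$ with $\g i_i\ne0$. Let $\Phi(g)$ be the image of $\g j_g$ in $\End(\g w)$. By Lemma \ref{step1},
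$\Phi$ takes rational values at generic points of $\Gamma$. By Lemma \ref{invariant}, it is invariant under $G_i$. For
$v\in V_i$ we have $\g j_{vg}=\Ad(v)\g j_g$. So $\Phi(\gamma)$ is normalized by $V_i$, and it contains the image of
$[\g i,\g v_i]$.

The image of $\g i$ is an ideal of $\Phi(\gamma)$, and $[\g i,\g v_i]=[\g i,[\g i,\g v_i]]$ by complete reducibility. So
the image of $[\g i,\g v_i]$ is an ideal of the image of $\g i$. It consists of nilpotent endomorphisms, hence it is
zero. This means that $[\g i,\g v_i]\subset\g z$.

If $\g v_i$ were not abelian, (P1) would show that $\g i$ acts trivially on $\g v_i/[\g v_i,\g v_i]$. It would then act
trivially on $\g v_i$, contradicting (P1). So $\g v_i$ is abelian and irreducible, and
$\g v_i=[\g i,\g v_i]\subset\g z$. By (P1) again, $\g w_i=\g v_i$. The rational subalgebra $[\g w,\g w]$ thus projects
trivially to $\g g_i$, and it vanishes by irreducibility.
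\end{proof}

\begin{lem}\label{step3}
The group $W$ is horospherical.
\end{lem}

\begin{proof}
We now have $\g w=\g z$, and $\g w_i=\g v_i$ for all $i\in I_0$. Let $\g b\supset\g c$ be the normalizer of $\g w$. We
first observe that
\begin{equation}\label{derivative}
[x,\g g]\subset\g w+\Ad(\gamma)\g b\qquad\text{for all }x\in\g j_\gamma.
\end{equation}
Indeed, let $g_t=\exp(t\eta)\gamma$ with $\eta\in\g g$. There is a smooth path $w(t)\in\g w$ with $w(0)=0$ and
$x+w(t)\in\g j_{g_t}$. Differentiating the relation $\Ad(\exp(-t\eta))(x+w(t))\in\Ad(\gamma)\g c$ gives
\eqref{derivative}.

The algebra $\g j_\gamma$ acts on $\g w$ in two ways: directly, and through $\Ad(\gamma)^{-1}$. By Lemma \ref{step1}, its
image in $\End(\g w)\oplus\End(\g w)$ is rational. Choose a non-zero $\BR$-diagonalizable $s\in\g i$. For $i\in I_0$,
Corollary \ref{free} gives $\g v_i\cap\Ad(\gamma)\g p_i=0$. So the Killing form pairs $\g v_i$ perfectly with
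$\Ad(\gamma)\g v_i$. Hence the two endomorphisms of $\g w$ defined by $s$ have the same rank, and this rank is non-zero.

We now complexify. Apply an automorphism of $\BC$ to this pair of endomorphisms. By rationality, the resulting pair comes
from a semisimple element $x\in\g j_\gamma$. Put $y=\Ad(\gamma)^{-1}x\in\g b$. Then $\dim[x,\g w]=\dim[y,\g w]$. So by
\eqref{derivative}, the rank of $y$ on $\g g/\g b$ is at most its rank on $\g w$.

By (P3), there is a parabolic subalgebra $\g q=\g l'+\g u$ with $\g b\subset\g q$ and $\g w\subset\g u$. We may assume
$y\in\g l'$. The dual of $\g g/\g b$ is $\g b^\perp\supset\g u\supset\g w$. So $y$ acts trivially on $\g b^\perp/\g w$,
which says that
$$[y,\g u]\subset\g w\qquad\text{and}\qquad[y,\g q]\subset\g b.$$

The subalgebra $\g l''$ generated by $[y,\g l']$ is an ideal of $\g l'$, and it normalizes $\g w$. Let $\g u'$ be the
$\g l''$-module generated by $[y,\g u]$, so that $\g u'\subset\g w$. It is stable under the centralizer of $y$ in $\g l'$,
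hence under all of $\g l'$. Therefore $\g u=\g u'\oplus\g u^0$ for an $\g l'$-module $\g u^0$ centralized by $y$. We have
$[\g u^0,\g u']\subset\g u'$, because $\g u'$ is the $\g l'$-span of $[y,\g u]$. As $\g u'$ is abelian, it is an ideal of
$\g q$.

Consider a simple factor of $\g g_\BC$ to which $[y,\g w]$ projects non-trivially. In this factor $y$ acts non-trivially on
$\g u$, hence on the degree one part of $\g u$. So $\g u'$ contains a simple root space of the factor, and therefore a
non-zero horospherical subalgebra of it. Since $\g w$ is abelian, (P1) shows that this subalgebra is the whole projection of
$\g w$ to the factor.

Finally, let the automorphism of $\BC$ vary. The spaces $[y,\g w]$ run through the Galois conjugates of a non-zero subspace
of $\g w$, so their sum is rational and non-zero. By irreducibility it projects non-trivially to every $\g g_i$. Being real,
it projects non-trivially to every simple factor of $\g g_\BC$. Thus $\g w$ is a sum of horospherical subalgebras, one in
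each factor.
\end{proof}

So $\Delta$ is an irreducible lattice in the non-trivial horospherical subgroup $W$. By Theorem \ref{BM}, $\Gamma$ is a
lattice. This contradiction proves part (1) of the Main Theorem.

\subsection{Reducible groups}
We drop the standing assumptions and prove part (2). A finitely generated linear group has a neat subgroup of finite index
\cite[Theorem 6.11]{Rag}. Subgroups and projections of neat groups are neat, and in particular torsion-free.

\begin{prop}\label{nofactor}
Let $\Gamma\subset G$ be a neat, Zariski dense discrete subgroup. If there is no non-empty $I$ for which $\Gamma\cap G_I$ is a
lattice in $G_I$, then $\cd\Gamma\le n-r$.
\end{prop}

\begin{proof}
We use induction on $k$. Let $I$ be minimal with $\Gamma\cap G_I\ne1$, and let $I'$ be its complement. The Zariski closure of
$\Gamma\cap G_I$ is normal in $G$, so it equals $G_I$. The projection $\Gamma_I$ of $\Gamma$ to $G_I$ normalizes a discrete
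Zariski dense subgroup, so it is discrete. It is also irreducible. Indeed, suppose that a non-trivial element of $\Gamma_I$ lay
in a smaller product of factors. Its commutators with $\Gamma\cap G_I$ would contradict the minimality of $I$.

If $\Gamma_I$ were a lattice, then $\Gamma\cap G_I$ would have finite index in it, by the normal subgroup theorem \cite{Mar}.
This is excluded, so $\cd\Gamma_I\le n_I-r_I$ by part (1).

The kernel $\Gamma\cap G_{I'}$ is Zariski dense in a product of some of the factors of $G_{I'}$. By induction, its
cohomological dimension is at most $n_{I'}-r_{I'}$. Adding the two bounds proves the claim.
\end{proof}

Now let $\Gamma$ be finitely generated. We may assume that it is neat. Choose $I$ maximal, possibly empty, such that
$\Gamma_1=\Gamma\cap G_I$ is a lattice in $G_I$. Let $I'$ be the complement and $\Gamma_2=\Gamma\cap G_{I'}$. The projection of
$\Gamma$ to $G_I$ normalizes $\Gamma_1$, so it is discrete and contains $\Gamma_1$ with finite index. Hence
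$\Gamma_1\times\Gamma_2$ has finite index in $\Gamma$. By the maximality of $I$, Proposition \ref{nofactor} applies to
$\Gamma_2\subset G_{I'}$. This completes the proof of the Main Theorem.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Since $\cd\Gamma\ge\hd\Gamma>n-r$, the set $I$ in part (2) is not empty. The lattice $\Gamma_1$ is virtually a product of
irreducible lattices, which refines $I\sqcup I'$ to a partition into blocks. No block, including $I'$, can consist of a single
index, because $\Gamma$ would project discretely to that factor. If $k\le3$, there is therefore only one non-empty block, and
$\Gamma$ is an irreducible lattice.
\end{proof}

\end{document}
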